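\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\tp}{\otimes}
\newcommand{\tr}{\triangleright}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\vf}{\mathfrak{v}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
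\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Base algebras and moment maps\\ for quantum group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every action of the quantum group $\U_q(\g)$, $q$ not a root of unity, on a prime Calabi--Yau algebra comes from a quantum moment map, provided the Cartan part preserves the volume. The moment map is unique. It is defined on one of finitely many explicit base algebras, labelled by generalized Belavin--Drinfeld triples. Here $\g$ is any symmetrizable Kac--Moody algebra, and neither a classical limit nor integrability of the action is assumed. For simple $\g$ it follows that the action is either induced from a parabolic subalgebra or Hamiltonian up to a diagram automorphism, and that equivariant vector bundles are bimodules. The same conclusions hold, at the generic point, for equivariant star products on all homogeneous spaces.
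\end{abstract}
{\small \underline{Key words}: base algebras, quantum moment maps, Calabi--Yau algebras, Belavin--Drinfeld triples, equivariant quantization.\\
\underline{AMS classification codes}: 17B37, 16T05, 16E40, 53D55.}
\tableofcontents

\section{Introduction}

Poisson homogeneous spaces of a simple group $G$ with the standard Poisson structure are well understood. Drinfeld, \cite{Dr}, attached to each point of such a space a Lagrangian subalgebra of $\g\oplus\g$, and this assignment plays the role of a moment map. The Lagrangian subalgebras were listed by Karolinsky, \cite{Kar}. Their main invariant is a generalized Belavin--Drinfeld triple, that is, an isometry $\tau\colon S\to S'$ between two sets of simple roots, \cite{Sch,EL}. If $S$ is a proper subset, the space fibres over a flag variety. Otherwise it covers a twisted conjugacy class.

On the quantum side there are many constructions. Donin and Mudrov, \cite{DM}, introduced base algebras as the domains of dynamical parameters, and quantized semisimple orbits together with their vector bundles. Other families of homogeneous spaces were quantized in \cite{Le,EEM,DCM}. Much less is known in the opposite direction: given an algebra with an action of $\U_q(\g)$, what structure must it have? There are answers for $\mathfrak{sl}_2$, \cite{EO}, for prescribed fusion rules in type $A$, \cite{Ho}, and for some actions on quantum affine spaces, \cite{DS,DHL}. Quantum moment maps, \cite{Lu,Sa}, are usually taken as additional data, and the existence theorem of \cite{Xu} concerns undeformed Lie algebras.

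We show that for a large class of algebras the moment map exists automatically, and we determine the base algebra on which it is defined. Let $\A$ be a prime Calabi--Yau algebra with an action of $\U_q(\g)$ whose Cartan part preserves the volume. The main example is the skew field of a quantum torus with homogeneous generators. We prove that the Chevalley generators act by $q$-commutators with uniquely determined elements $x_i,y_i\in\A$, which we call potentials. The potentials obey the Serre relations and
$$
x_iy_j-q^{-(\al_i,\al_j)}y_jx_i=\delta_{ij}+c_{ij},
$$
where the $c_{ij}$ are normal elements. The pairs $(i,j)$ with $c_{ij}\neq0$ form the graph of an isometry $\tau\colon S\to S'$. These relations define a base algebra $\B_\tau$ in the sense of \cite{DM}. Thus the actions of $\U_q(\g)$ on $\A$ are classified by a triple $\tau$ and a moment map $\B_\tau\to\A$ (Theorem \ref{main}). This is a non-formal quantum counterpart of Drinfeld's map.

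The classical alternative survives. If $S$ is proper, $\A$ contains the quantized big cell of $G/P_S$, and its locally nilpotent part splits into this cell and a fibre. Otherwise $\tau$ is a diagram automorphism and the action is Hamiltonian (Theorem \ref{alternative}). For a quantum affine algebra acting on an algebra of finite Gelfand--Kirillov dimension, only the second case occurs (Corollary \ref{affine}). For star products on homogeneous spaces no Calabi--Yau hypothesis is needed (Theorem \ref{homog}).

The closest earlier results treat algebras finite over their centers. Etingof and Walton, \cite{EW}, used the fact that skew-primitive elements act on a field by inner skew derivations, and Etingof and Negron, \cite{EN}, extended it to central simple division algebras. Skew derivations of quantum tori, though not of their skew fields, were computed in \cite{Jo}. Borel subalgebras were realized inside particular localized quantum spaces in \cite{FSW}, and we borrow the word ``potential'' from the cluster realization of \cite{GS}. Our argument is homological. It combines Van den Bergh duality, \cite{VdB}, with the fact that an automorphism acts trivially on the Hochschild homology twisted by it, \cite{GJ}. For graded actions, a link between the Calabi--Yau property and rigidity of Hopf actions appears in \cite{CWZ}. The elements $c_{ij}$ are analogous to the linking parameters of \cite{AS}.

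Two questions remain open here. We do not prove that the skew field of every noncommutative homogeneous space is Calabi--Yau, and some hypothesis on $\A$ is necessary (Remark \ref{limits}). Nor do we list the quotients of $\B_\tau$.

Section \ref{s2} fixes the definitions. Section \ref{s3} constructs the algebras $\B_\tau$ and shows that they govern all inner actions. Section \ref{s4} proves that actions on Calabi--Yau algebras are inner. Section \ref{s5} derives the alternative and describes vector bundles. Section \ref{s6} deals with star products.

\section{Base algebras and moment maps}\label{s2}

\subsection{Quantum groups}
Let $k$ be a field of characteristic zero and let $q\in k^\times$ be not a root of unity. Let $(a_{ij})_{i,j\in I}$ be the Cartan matrix of a symmetrizable Kac--Moody algebra $\g$. The root lattice $\Z^I$ carries the symmetric form $(\al_i,\al_j)=b_{ij}=d_ia_{ij}$, where the $d_i$ are positive integers. Let $\Gamma=\{K_\la\mid\la\in\Z^I\}$ be this lattice written multiplicatively, and put $K_i=K_{\al_i}$. A vector of a $\Gamma$-module has weight $\la$ if each $K_\nu$ multiplies it by $q^{(\la,\nu)}$.

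Let $\tilde\U$ be the Hopf algebra freely generated by $\Gamma$ and by elements $e_i,f_i$ that have weights $\al_i,-\al_i$ under conjugation. The $K_\la$ are group-like, and
$$
\Delta(e_i)=e_i\tp1+K_i\tp e_i,\qquad \Delta(f_i)=f_i\tp1+K_i\tp f_i.
$$
For $i\neq j$ let $S_{ij}$ denote the quantum Serre polynomial, of degree $\bt_{ij}=(1-a_{ij})\al_i+\al_j$. The quantum group $\U=\U_q(\g)$ is the quotient of $\tilde\U$ by the elements
\begin{equation}\label{rel}
S_{ij}(e),\qquad S_{ij}(f),\qquad L_{ij}=e_if_j-q^{-b_{ij}}f_je_i-\delta_{ij}(1-K_i^2).
\end{equation}
In the usual generators, $e_i=E_i$ and $f_i=(q^{-d_i}-q^{d_i})F_iK_i$. Each element $P$ of (\ref{rel}) is skew-primitive in $\tilde\U$:
\begin{equation}\label{prim}
\Delta(P)=P\tp1+g_P\tp P.
\end{equation}
Here $g_P=K_{\bt_{ij}}$ for the Serre elements, \cite[4.10]{Ja}, and $g_P=K_iK_j$ for $L_{ij}$, by direct computation. We write $\U^+$ and $\U^-$ for the subalgebras of $\U$ generated by the $e_i$ and by the $f_i$.

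\subsection{Moment maps}
The action of $\U$ is denoted by $\tr$, and a left coaction by $\delta(\ell)=\ell^{(1)}\tp\ell^{[2]}$.

\begin{definition}[\cite{DM}]
A left $\U$-module algebra and left $\U$-comodule algebra $\Lc$ is a \emph{base algebra} if for all $h\in\U$ and $\ell,\ell'\in\Lc$
\begin{gather}
\delta(h^{(1)}\tr\ell)\,(h^{(2)}\tp1)=h^{(1)}\ell^{(1)}\tp h^{(2)}\tr\ell^{[2]},\label{YD}\\
\ell\ell'=(\ell^{(1)}\tr\ell')\,\ell^{[2]}.\label{comm}
\end{gather}
\end{definition}

\begin{definition}[cf. \cite{Lu,Sa}]
Let $\Lc$ be a base algebra and $\A$ a $\U$-module algebra. A homomorphism of module algebras $\mu\colon\Lc\to\A$ is a \emph{moment map} if
\begin{equation}\label{mom}
\mu(\ell)\,a=(\ell^{(1)}\tr a)\,\mu(\ell^{[2]}),\qquad \ell\in\Lc,\ a\in\A.
\end{equation}
\end{definition}
\noindent
The elements $\ell$ obeying (\ref{mom}) form a subalgebra, so it suffices to check (\ref{mom}) on generators.

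\subsection{Inner skew derivations}
Let $g$ be an automorphism of an algebra $\A$. A \emph{$g$-derivation} is a linear map $D$ with $D(ab)=D(a)b+g(a)D(b)$. For example, $e_i$ and $f_i$ act on a module algebra by $K_i$-derivations. A $g$-derivation is \emph{inner} if it has the form
$$
\ad_g x\colon\ a\mapsto xa-g(a)x,\qquad x\in\A.
$$
An element $n$ is \emph{$g$-normal} if $\ad_gn=0$.

\begin{lemma}\label{calc}
Let $\Gamma$ act on $\A$ by automorphisms and let $x_i,y_i\in\A$ have weights $\al_i,-\al_i$. Put
\begin{equation}\label{cij}
c_{ij}=x_iy_j-q^{-b_{ij}}y_jx_i-\delta_{ij}.
\end{equation}
Then $e_i\mapsto\ad_{K_i}x_i$, $f_i\mapsto\ad_{K_i}y_i$ makes $\A$ a $\tilde\U$-module algebra. The action factors through $\U$ if and only if $S_{ij}(x)$ and $S_{ij}(y)$ are $K_{\bt_{ij}}$-normal and $c_{ij}$ is $K_iK_j$-normal, for all $i,j$.
\end{lemma}
\begin{proof}
Let $\phi\colon\tilde\U\to\A\rtimes\Gamma$ be the homomorphism that is the identity on $\Gamma$ and sends $e_i,f_i$ to $x_i,y_i$. The adjoint action of $\tilde\U$ through $\phi$ preserves $\A$ and is given on generators by the stated formulas. By (\ref{prim}), an element $P$ of (\ref{rel}) acts by $a\mapsto\phi(P)a-g_P(a)\phi(P)$. We have $\phi(L_{ij})=c_{ij}+\delta_{ij}K_i^2$, and the term $K_i^2$ cancels in this expression.
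\end{proof}

\section{Base algebras of Belavin--Drinfeld type}\label{s3}

\subsection{The algebras $\B_\tau$}
A \emph{triple} is a bijection $\tau\colon S\to S'$ between subsets of $I$ such that $b_{\tau(i)\tau(j)}=b_{ij}$ for $i,j\in S$. No nilpotency condition is imposed. For $i\in S$ put $g_i=K_iK_{\tau(i)}$.

\begin{definition}
The algebra $\B_\tau$ is generated by $x_i,y_i$, $i\in I$, and $c_i$, $i\in S$, of degrees $\al_i$, $-\al_i$ and $\al_i-\al_{\tau(i)}$. The relations are
\begin{gather}
S_{ij}(x)=S_{ij}(y)=0,\label{B1}\\
x_iy_j-q^{-b_{ij}}y_jx_i=\delta_{ij}+\delta_{\tau(i)j}\,c_i,\label{B2}\\
c_iw=q^{(\al_i+\al_{\tau(i)},\,\wt\,w)}\,wc_i\quad\text{for every generator } w \text{ of degree } \wt\,w.\label{B3}
\end{gather}
The last term of (\ref{B2}) is absent for $i\notin S$.
\end{definition}

The relations are homogeneous, so $\Gamma$ acts on $\B_\tau$, and (\ref{B3}) says that $c_i$ is $g_i$-normal. Let $\A$ be an algebra with a $\Gamma$-action. We call a homomorphism $\mu\colon\B_\tau\to\A$ \emph{admissible} if it is $\Gamma$-equivariant and each $\mu(c_i)$ is $g_i$-normal in $\A$.

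\begin{propn}\label{base}
The formulas $e_i\mapsto\ad_{K_i}x_i$, $f_i\mapsto\ad_{K_i}y_i$ and
$$
\delta(x_i)=e_i\tp1+K_i\tp x_i,\qquad\delta(y_i)=f_i\tp1+K_i\tp y_i,\qquad\delta(c_i)=g_i\tp c_i
$$
make $\B_\tau$ a base algebra. Every moment map $\B_\tau\to\A$ is admissible. Conversely, for an admissible $\mu\colon\B_\tau\to\A$, the action of $\Gamma$ on $\A$ has a unique extension to an action of $\U$ for which $\mu$ is a moment map.
\end{propn}
\begin{proof}
By Lemma \ref{calc}, an admissible $\mu$ defines an action of $\U$ on $\A$. This applies to the identity map of $\B_\tau$, and $\mu$ intertwines the two actions.

We check that $\delta$ respects the relations. If $P$ is a polynomial in $e_i,f_i$, its value on $\delta(x_i),\delta(y_i)$ is obtained from $\Delta(P)$ by substituting $x_i,y_i$ in the second factor. So (\ref{prim}) gives (\ref{B1}). It also shows that the left side of (\ref{B2}) is mapped to
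$$
\delta_{ij}(1-K_i^2)\tp1+K_iK_j\tp(\delta_{ij}+\delta_{\tau(i)j}c_i)=\delta_{ij}\,1\tp1+\delta_{\tau(i)j}\,g_i\tp c_i,
$$
as required. Relation (\ref{B3}) is respected because $\delta$ preserves the total degree. Coassociativity is clear on generators.

The elements $h$ obeying (\ref{YD}) for all $\ell$ form a subalgebra. It contains $\Gamma$, since $\delta$ preserves the degree. For $h=e_i$, drop the index. The left side of (\ref{YD}) is
\begin{align*}
\delta\bigl(x\ell-K(\ell)x\bigr)+\delta(K(\ell))(e\tp1)&=\delta(x)\delta(\ell)-\delta(K(\ell))(K\tp x)\\
&=e\ell^{(1)}\tp\ell^{[2]}+K\ell^{(1)}\tp e\tr\ell^{[2]},
\end{align*}
which is the right side. The case $h=f_i$ is the same.

On generators, (\ref{mom}) says that $e_i$ and $f_i$ act by $\ad_{K_i}\mu(x_i)$ and $\ad_{K_i}\mu(y_i)$, and that $\mu(c_i)$ is $g_i$-normal. This proves the assertions about moment maps. For $\mu=\id$ it proves (\ref{comm}).
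\end{proof}

The next proposition shows that the relations do not collapse. In particular, $c_i\neq0$ in $\B_\tau$.

\begin{propn}\label{PBW}
The $x_i$ and the $y_i$ generate copies of $\U^+$ and $\U^-$ in $\B_\tau$. Multiplication identifies $\B_\tau$ with $\U^+\tp k[c]\tp\U^-$, where $k[c]$ has a basis of ordered monomials in the $c_i$.
\end{propn}
\begin{proof}
First omit (\ref{B1}). Use (\ref{B2}) and (\ref{B3}) to move the $x$'s to the left and the $y$'s to the right, and to order the $c$'s. Since $\tau$ is an isometry, the two relations (\ref{B3}) between $c_i$ and $c_j$ agree, and the relation of $c_i$ with itself is empty. Every overlap consists in moving some $c_i$ through a homogeneous relation, so it is resolvable. By the diamond lemma, \cite{Be}, the resulting algebra is $k\langle x\rangle\tp k[c]\tp k\langle y\rangle$.

Let $r'_j$ and $r_j$ be Lusztig's skew derivations of $k\langle x\rangle$. They delete one letter $x_j$ from a word, with the factor $q^{(\al_j,\nu)}$, where $\nu$ is the degree of the part to the left, respectively to the right, of that letter. For $u\in k\langle x\rangle$ of degree $\bt$, relations (\ref{B2}) and (\ref{B3}) give
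\begin{equation}\label{der}
y_ju-K_j(u)y_j=-q^{b_{jj}}r'_j(u)-q^{(\al_j,\bt)}r_i(u)\,c_i,\qquad i=\tau^{-1}(j).
\end{equation}
The last term is absent for $j\notin S'$. The maps $r_j,r'_j$ are components of the coproduct, so they kill the Serre elements by (\ref{prim}). Hence they preserve the ideal $N^+\subset k\langle x\rangle$ generated by these elements. Therefore $N^+\tp k[c]\tp k\langle y\rangle$ is a two-sided ideal. The same computation with $q^{-1}$ in place of $q$ applies to the $y$'s.
\end{proof}

\begin{example}\label{extremes}
For $S=\emptyset$, the algebra $\B_\emptyset$ is the $q$-boson algebra of \cite{Kas}. For $\tau=\id_I$, the assignment $x_i\mapsto e_i$, $y_i\mapsto f_i$, $c_i\mapsto-K_i^2$ embeds $\B_\tau$ in $\U$. Its moment maps are then quantum moment maps in the usual sense. For a diagram automorphism $\tau$, the algebra $\B_\tau$ is a twisted version of this subalgebra of $\U$; compare \cite{DCM}.
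\end{example}

\subsection{Potentials}
\begin{lemma}\label{normal}
Let $\A$ be a prime algebra with a $\Gamma$-action, and let $g,g'\in\Gamma$. A $g$-normal element $n$ is fixed by $g$. If $n\neq0$ is $g$-normal, $n'\neq0$ is $g'$-normal, $g(n')=sn'$ and $g'(n)=s'n$ with $s,s'\in k$, then $ss'=1$.
\end{lemma}
\begin{proof}
Since $n\A=\A n$ and $\A$ is prime, a non-zero $n$ is not a zero divisor. Now use $nn=g(n)n$ and $nn'=sn'n=ss'nn'$.
\end{proof}

\begin{thm}\label{inner}
Let $\A$ be a prime $\U$-module algebra on which all $e_i$ and $f_i$ act by inner skew derivations. Then there is a unique pair consisting of a triple $\tau$ and a moment map $\mu\colon\B_\tau\to\A$ with $\mu(c_i)\neq0$ for all $i\in S$.
\end{thm}
\begin{proof}
Write $e_i=\ad_{K_i}x'$ and put $s=q^{b_{ii}}\neq1$. Since $K_ie_iK_i^{-1}=se_i$, the element $n=K_i(x')-sx'$ is $K_i$-normal. By Lemma \ref{normal} it is fixed by $K_i$. Hence $x_i=x'+n/(s-1)$ satisfies
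$$
e_i=\ad_{K_i}x_i,\qquad K_i(x_i)=sx_i.
$$
These two properties determine $x_i$. Indeed, the difference of two solutions is $K_i$-normal and has $K_i$-eigenvalue $s$, so it is zero. The element $q^{-(\la,\al_i)}K_\la(x_i)$ is also a solution. Thus $x_i$ has weight $\al_i$. In the same way $f_i=\ad_{K_i}y_i$ for a unique $y_i$ of weight $-\al_i$. We call $x_i,y_i$ the \emph{potentials} of the action.

By Lemma \ref{calc}, the elements $S_{ij}(x)$ and $S_{ij}(y)$ are $K_{\bt_{ij}}$-normal. Their weights are $\pm\bt_{ij}$, and
$$
(\bt_{ij},\bt_{ij})=2d_i(1-a_{ij})+2d_j>0.
$$
So they vanish, by Lemma \ref{normal}.

The element $c_{ij}$ of (\ref{cij}) is $K_iK_j$-normal of weight $\al_i-\al_j$. If $c_{ij}\neq0$ and $c_{lm}\neq0$, Lemma \ref{normal} gives
$$
0=(\al_i+\al_j,\al_l-\al_m)+(\al_l+\al_m,\al_i-\al_j)=2(b_{il}-b_{jm}).
$$
An entry of $(b_{ij})$ is positive exactly when it is diagonal. Hence $i=l$ if and only if $j=m$. So the pairs $(i,j)$ with $c_{ij}\neq0$ form the graph of a triple $\tau$. The potentials and the elements $c_{i\tau(i)}$ define an admissible homomorphism $\mu$. It is a moment map by Proposition \ref{base}.

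Any moment map sends the generators $x_i,y_i$ to the potentials. This proves uniqueness.
\end{proof}

\section{Actions on Calabi--Yau algebras}\label{s4}

\subsection{Calabi--Yau algebras}
We write $H_\bullet(\A,M)$ and $H^\bullet(\A,M)$ for Hochschild homology and cohomology.

\begin{definition}
An algebra $\A$ is \emph{Calabi--Yau} with \emph{volume} $\eta\in H_d(\A,\A)$ if the cap product
$$
\eta\cap-\colon H^i(\A,M)\to H_{d-i}(\A,M)
$$
is bijective for all $i$ and all bimodules $M$.
\end{definition}
\noindent
Calabi--Yau algebras in the usual sense have this property, by Van den Bergh duality, \cite{VdB,La}.

\begin{example}[Quantum tori]\label{torus}
Let $\A$ be a twisted group algebra of $\Z^d$, with basis $u_\gamma$. Let $\Z^d$ act on a bimodule $M$ by conjugation. The map
$$
m\tp u_{\gamma_1}\tp\dots\tp u_{\gamma_p}\mapsto u_{\gamma_1}\cdots u_{\gamma_p}m\tp[\gamma_1|\dots|\gamma_p]
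$$
identifies Hochschild homology with the homology of $\Z^d$. There is a similar identification in cohomology, and the cap products correspond. The fundamental class of $\Z^d$ corresponds to a combination $\eta$ of the chains $(u_{\gamma_1}\cdots u_{\gamma_d})^{-1}\tp u_{\gamma_1}\tp\dots\tp u_{\gamma_d}$. By Poincar\'e duality for $\Z^d$, it is a volume. It is fixed by every automorphism that rescales the $u_\gamma$.
\end{example}

\begin{example}[Localizations]\label{loc}
Let $\A'$ be a two-sided Ore localization of $\A$. Then $\A'$ is flat over $\A$ on both sides and $\A'\tp_\A\A'=\A'$. So $\A$ and $\A'$ have the same Hochschild homology and cohomology with coefficients in $\A'$-bimodules. Hence the image of a volume of $\A$ is a volume of $\A'$.
\end{example}

\subsection{The vanishing theorem}
\begin{thm}\label{vanish}
Let $\A$ be a Calabi--Yau algebra and $g$ an automorphism fixing its volume. Let $D$ be a $g$-derivation with $gDg^{-1}=sD$, where $s\in k$ and $s\neq1$. Then $D$ is inner.
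\end{thm}
\begin{proof}
Let $M$ be $\A$ with the bimodule structure $a\cdot m\cdot b=g(a)mb$. Then $D$ defines a class $[D]\in H^1(\A,M)$, which vanishes exactly when $D$ is inner. The automorphism $g$ acts on the Hochschild chains $M\tp\A^{\tp n}$ factorwise.

This action is trivial on homology, \cite{GJ}. To recall why, let $b$ be the Hochschild differential and $b'$ the same sum without its last term. Put
$$
t(a_0\tp\dots\tp a_n)=(-1)^ng(a_n)\tp a_0\tp\dots\tp a_{n-1},\qquad N=1+t+\dots+t^n,
$$
and $\sigma(a_0\tp\dots\tp a_n)=1\tp a_0\tp\dots\tp a_n$. As in the untwisted case, $b(1-t)=(1-t)b'$, $b'N=Nb$ and $b'\sigma+\sigma b'=1$. So $B=(1-t)\sigma N$ satisfies
$$
bB+Bb=(1-t)N=1-t^{n+1}=1-g^{\tp(n+1)}.
$$

Represent $\eta$ by a cycle $\sum a_0\tp\dots\tp a_d$. Then $\eta\cap[D]$ is represented by $\sum g(a_0)D(a_1)\tp a_2\tp\dots\tp a_d$. Applying $g$ to this chain, we get
$$
\eta\cap[D]=g(\eta\cap[D])=g(\eta)\cap[gDg^{-1}]=s\,\eta\cap[D].
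$$
Hence $\eta\cap[D]=0$, and so $[D]=0$.
\end{proof}

\subsection{Classification of actions}
\begin{thm}\label{main}
Let $\A$ be a prime Calabi--Yau algebra, and let $\Gamma$ act on $\A$ by automorphisms fixing the volume. The extensions of this action to a structure of $\U_q(\g)$-module algebra are in bijection with the pairs $(\tau,\mu)$, where $\tau\colon S\to S'$ is a triple and $\mu\colon\B_\tau\to\A$ is an admissible homomorphism with $\mu(c_i)\neq0$ for all $i\in S$. The pair corresponding to an action is its unique moment map of this form.
\end{thm}
\begin{proof}
Given an action, apply Theorem \ref{vanish} to $e_i$ and $f_i$, with $g=K_i$ and $s=q^{\pm b_{ii}}$. Then apply Theorem \ref{inner}. The inverse construction is Proposition \ref{base}.
\end{proof}

\begin{corollary}\label{toric}
Let $\A$ be a $\U$-module algebra and an Ore domain. Suppose that its skew field of fractions $Q$ is also the skew field of a quantum torus whose generators are eigenvectors of $\Gamma$. Then the action extends to $Q$ and has a unique moment map $\B_\tau\to Q$ not vanishing on any $c_i$.
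\end{corollary}
\begin{proof}
Automorphisms and skew derivations of $\A$ extend uniquely to $Q$, so $\tilde\U$ acts on $Q$. The elements (\ref{rel}) act by skew derivations vanishing on $\A$, hence by zero. By Examples \ref{torus} and \ref{loc}, Theorem \ref{main} applies to $Q$.
\end{proof}

The hypothesis holds for quantum cluster algebras with a seed of $\Gamma$-eigenvectors, \cite{BZ}. By \cite{Ca}, it also holds for quantum nilpotent algebras, such as quantum affine spaces and quantum matrices, when $\Gamma$ acts through their torus.

\begin{example}
Let $\U_q(\mathfrak{sl}_2)$ act on the quantum plane $uv=qvu$ by $K(u)=qu$, $K(v)=q^{-1}v$, $E(v)=u$, $F(u)=v$ and $E(u)=F(v)=0$. The potentials are
$$
x=(1-q^{-2})^{-1}uv^{-1},\qquad y=vu^{-1}.
$$
They satisfy $xy-q^{-2}yx=1$, so the triple is empty.
\end{example}

\begin{remark}\label{limits}
Theorem \ref{main} has no analog at $q=1$. The polynomial algebra on a representation of a simple group is Calabi--Yau with an invariant volume, and it has no inner derivations. For $q\neq1$ a hypothesis on $\A$ is still needed. On the tensor algebra of a non-trivial finite dimensional module, the $e_i$ preserve the degree. Potentials would have no constant term, so the $e_i$ would act by zero.
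\end{remark}

\section{Induced and Hamiltonian actions}\label{s5}

\subsection{Quantum big cells}
In this subsection and the next we assume that $\g$ is of finite type or that $q$ is transcendental.

Let $\Cc\simeq\U^+$ be the subalgebra of $\B_\emptyset$ generated by the $x_i$. By (\ref{der}) it is a submodule, and $f_j$ acts on it by $-q^{b_{jj}}r'_j$. For $d\in\U^-$ and $u\in\Cc$, let $\langle d,u\rangle$ be the constant term of $d\tr u$. Up to non-zero factors this is the standard pairing of $\U^-$ with $\U^+$. Under our assumption it is perfect in each degree, see \cite[8.30]{Ja} and \cite[33.1.3]{Lus}.

Fix $J\subset I$. Let $\Cc_J\subset\Cc$ be the subalgebra generated by the elements
\begin{equation}\label{gens}
e_{j_1}\cdots e_{j_m}\tr x_i,\qquad i\notin J,\quad j_1,\dots,j_m\in J,\quad m\geq0.
\end{equation}
This is the quantized big cell of $G/P_J$. We have $f_j\tr x_i=-q^{b_{ii}}\delta_{ij}$. By the relations $L_{ij}$, the span of $1$ and the elements (\ref{gens}) is therefore stable under all $f_j$. It is also stable under $e_j$, $j\in J$, while $e_i$ with $i\notin J$ acts by a $q$-commutator with $x_i\in\Cc_J$. So $\Cc_J$ is a submodule. By (\ref{YD}) it is a subcomodule as well, hence a base algebra.

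Let $\U_J^\pm\subset\U^\pm$ be generated by the $e_j$, respectively the $f_j$, with $j\in J$. Let $\Dc_J\subset\U^-$ be the subalgebra generated by the images of $f_i$, $i\notin J$, under the adjoint action of $\U_J^-$.

\begin{lemma}\label{pair}
We have $\Delta(\Dc_J)\subset\U\tp\Dc_J$ and $\U^-=\U_J^-\Dc_J$. The pairing of $\Dc_J$ with $\Cc_J$ is perfect in each degree.
\end{lemma}
\begin{proof}
Write $\ad$ for the adjoint action and $\gamma$ for the antipode. The first assertion follows from
$$
\Delta(\ad(h)w)=h^{(1)}w^{(1)}\gamma(h^{(3)})\tp\ad(h^{(2)})w^{[2]},
$$
where $\Delta(w)=w^{(1)}\tp w^{[2]}$, applied to $w=f_i$ and $h\in\U_J^-$.

For $j\in J$ and homogeneous $d\in\Dc_J$, the product $df_j$ is a linear combination of $f_jd$ and $\ad(f_j)d\in\Dc_J$. So $\U_J^-\Dc_J$ is a right ideal of $\U^-$ containing $1$. This proves the second assertion.

Let $u\in\Cc_J$ be homogeneous and orthogonal to $\Dc_J$. The algebra $\Cc_J$ has no component of non-zero degree in $\Z^J$. Hence $\langle hd,u\rangle=0$ whenever $h\in\U^-_J$ is homogeneous of non-zero degree and $d\in\Dc_J$. So $u$ is orthogonal to $\U^-$, and $u=0$. Thus the components of $\Cc_J$ have dimensions at most those of $\Dc_J$. Exchanging $(x,e)$ with $(y,f)$ and $q$ with $q^{-1}$ gives the opposite inequality.
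\end{proof}

For a module algebra $\A$, let $\Rc$ be the set of elements killed by all sufficiently long monomials in the $f_i$. It is a module subalgebra. In finite type it contains all finite dimensional submodules. Put
$$
\Rc_J=\{r\in\Rc\mid d\tr r=\ve(d)r\ \text{ for all } d\in\Dc_J\}.
$$
This is a subalgebra, by Lemma \ref{pair}. The following factorization is a parabolic version of the one in \cite{BS}.

\begin{propn}\label{factor}
Let $\A\neq0$ be a module algebra. Every homomorphism of module algebras $\Cc_J\to\A$ is injective, and multiplication $\Phi\colon\Cc_J\tp\Rc_J\to\Rc$ is bijective.
\end{propn}
\begin{proof}
Pairing with a top component shows that every non-zero submodule of $\Cc_J$ contains $1$. This gives injectivity. By Lemma \ref{pair},
$$
d\tr(ur)=(d\tr u)r,\qquad d\in\Dc_J,\ u\in\Cc_J,\ r\in\Rc_J.
$$
Choose a linear projection $p\colon\Rc\to\Rc_J$. Define $\Psi\colon\Rc\to\Cc_J\tp\Rc_J$ by $\langle d,\Psi(a)\rangle=p(d\tr a)$ for $d\in\Dc_J$. This is possible since the pairing is perfect and $a$ is killed by almost all components of $\Dc_J$.

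The kernel of $\Psi$ is a $\Dc_J$-submodule meeting $\Rc_J$ trivially. By local nilpotency it is zero. If $u$ is homogeneous of height $n$, then $d\tr u=\langle d,u\rangle$ for all homogeneous $d$ of height at least $n$. So $\Psi\Phi(u\tp r)$ equals $u\tp r$ modulo terms of smaller height. Hence $\Psi\Phi$ is bijective, and so are $\Psi$ and $\Phi$.
\end{proof}

We say that $\A$ is \emph{induced from $P_J$} if it has a moment map $\Cc_J\to\A$. The algebra $\Rc_J$ then plays the role of the fibre over $G/P_J$.

\subsection{The alternative}
Let $\A$ be prime, and let $\mu\colon\B_\tau\to\A$ be a moment map with all $\mu(c_i)\neq0$. We omit $\mu$ from the notation. The $c_i$ are normal and are not zero divisors. So they can be inverted, and the action extends to $\A[c^{-1}]$ by Proposition \ref{base}. If $\A$ is simple, they are already invertible.

\begin{thm}\label{alternative}
The algebra $\A$ is induced from $P_J$ if and only if $J\supset S$. Hence exactly one of the following holds.
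\begin{enumerate}
\item $\A$ is induced from a proper parabolic subgroup. Then $S\neq I$, the big cell $\Cc_S$ embeds in $\A$, and $\Rc\simeq\Cc_S\tp\Rc_S$.
\item $\tau$ is an automorphism of the Dynkin diagram. We then call the action \emph{Hamiltonian}.
\end{enumerate}
In the second case, let $\g$ be of finite type and let $\la=\sum\la_i\al_i\in\Z^I$ be antidominant. Then $c^\la=\prod_ic_i^{\la_i}$ generates a finite dimensional submodule of $\A[c^{-1}]$. Each $x_i$, $y_i$ and $c_i$ is a ratio of elements of these submodules.
\end{thm}
\begin{proof}
In $\B_\tau$ and in $\A$ we have $f_j\tr x_i=-q^{b_{ij}}(\delta_{ij}+c_{ij})$. Let $J\supset S$. By Proposition \ref{PBW}, $\Cc$ is a subalgebra and a subcomodule of $\B_\tau$. For $i\notin J$ the $f_j$ act on $x_i$ as they do in $\B_\emptyset$. So they act in the same way on the elements (\ref{gens}), and hence on $\Cc_J$. Therefore $\mu$ restricts to a moment map on $\Cc_J$.

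Conversely, a moment map $\Cc_J\to\A$ sends $x_i$, $i\notin J$, to the potential. Equivariance then gives $c_{ij}=0$ for all $j$, that is, $i\notin S$. The alternative now follows from Proposition \ref{factor}.

Let $S=I$, and extend $\tau$ linearly to $\Z^I$. The element $c^\la$ is $K_{\la+\tau\la}$-normal of weight $\la-\tau\la$. Hence
\begin{align*}
e_i\tr(x_i^nc^\la)&=\bigl(1-q^{nb_{ii}+2(\al_i,\la)}\bigr)x_i^{n+1}c^\la,\\
f_i\tr(y_i^nc^\la)&=\bigl(1-q^{-nb_{ii}-2(\al_i,\tau\la)}\bigr)y_i^{n+1}c^\la.
\end{align*}
For antidominant $\la$, it follows that $c^\la$ is killed by powers of all $e_i$ and $f_i$. By the relations $L_{ij}$, every vector of $\U^+\tr c^\la$ is killed by powers of the $f_i$. In finite type, the quotient of $\U^\pm$ by a left ideal containing powers of all generators is finite dimensional, \cite[5.9]{Ja}. So $\U\tr c^\la=\U^-\U^+\tr c^\la$ is finite dimensional. For regular $\la$, the two formulas with $n=0$ express $x_i$ and $y_i$ as ratios. Finally, $\al_i$ is a difference of antidominant elements of $\Z^I$.
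\end{proof}

For $\tau=\id$, the elements $c^\la$ are, up to sign, the images of $K_{2\la}$. These are the generators of the locally finite part of $\U$, \cite{JL}.

\begin{corollary}\label{affine}
Let $\g$ be affine and $q$ transcendental. Let $\A$ be as in Theorem \ref{main} and of finite Gelfand--Kirillov dimension. Then every action of $\U_q(\g)$ on $\A$ extending that of $\Gamma$ is Hamiltonian.
\end{corollary}
\begin{proof}
Suppose $S\neq I$. Then $S$ is of finite type. By the Serre relations and \cite[5.9]{Ja}, the elements (\ref{gens}) span a finite dimensional space. So $\Cc_S$ is a finitely generated subalgebra of $\A$, and it has polynomial growth. So does $\U_S^+$. As in Lemma \ref{pair}, $\U^+$ is the product of these two subalgebras, so it has polynomial growth too. But $\U^+$ has the same character as the classical algebra $\U(\n^+)$, \cite[33.1.3]{Lus}, and $\n^+$ is infinite dimensional.
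\end{proof}

\subsection{Quantum vector bundles}
In \cite{DM}, line bundles on semisimple orbits acquire a second, right module structure. A moment map provides such a structure on all equivariant modules, cf. \cite{Sa}. By Theorem \ref{main}, it is therefore always present in the Calabi--Yau case.

\begin{propn}\label{bundles}
Let $\mu\colon\B_\tau\to\A$ be a moment map. The category of $\U$-equivariant left $\A$-modules is isomorphic to the category of $\Gamma$-equivariant $(\A,\B_\tau)$-bimodules $M$ such that $\mu(c_i)m=g_i(m)c_i$ for all $m\in M$ and $i\in S$.
\end{propn}
\begin{proof}
On an equivariant module $M$, define operators $\rho(\ell)=\mu(\ell^{[2]})\gamma^{-1}(\ell^{(1)})$, where $\gamma$ is the antipode. On generators,
$$
\rho(x_i)=(\mu(x_i)-e_i)K_i^{-1},\quad\rho(y_i)=(\mu(y_i)-f_i)K_i^{-1},\quad\rho(c_i)=\mu(c_i)g_i^{-1}.
$$
These three operators commute with $\A$. If $\rho(\ell')$ commutes with $\A$, then
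$$
\rho(\ell\ell')=\mu(\ell^{[2]})\rho(\ell')\gamma^{-1}(\ell^{(1)})=\rho(\ell')\rho(\ell).
$$
So $\rho$ is a right action commuting with $\A$, and it has the required properties.

Conversely, given such a bimodule, consider the triangular algebra $\bigl(\begin{smallmatrix}\A&M\\0&\B_\tau\end{smallmatrix}\bigr)$. The diagonal homomorphism from $\B_\tau$ to it is admissible. So Proposition \ref{base} makes $M$ an equivariant module, with $e_i\tr m=\mu(x_i)m-K_i(m)x_i$ and a similar formula for $f_i$. The two constructions are mutually inverse.
\end{proof}

\section{Star products on homogeneous spaces}\label{s6}

In this section $\g$ is a complex simple Lie algebra, $k=\C((\hbar))$ and $q=e^\hbar$. Let $X$ be an irreducible variety with function field $F$. By an \emph{equivariant star product} we mean an associative deformation $*$ of the product in $F[[\hbar]]$ that is a module algebra over $\U_\hbar(\g)$, with the Cartan subalgebra acting by undeformed vector fields. Thus $K_i=\exp(\hbar h_i)$, where $h_i$ is a derivation of both $F$ and $*$. If a star product and an action on $X$ are given by differential operators, they extend to $F[[\hbar]]$. The algebra $F((\hbar))$ is a skew field with an action of $\U$.

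Let $\{a,b\}=\hbar^{-1}(a*b-b*a)\bmod\hbar$ be the Poisson bracket, $\pi$ its bivector, and $\xi_a=\{a,\cdot\}$.

\subsection{Potentials as divergences}
\begin{propn}\label{formal}
Suppose that $X$ has a non-zero rational volume form preserved by all $h_i$ and all $\xi_a$. Then $e_i$ and $f_i$ act on $F((\hbar))$ by inner skew derivations.
\end{propn}
\begin{proof}
Put $h=h_i$ and $K=K_i$. Let $D$ be a $\C[[\hbar]]$-linear $K$-derivation of $F[[\hbar]]$ with $[h,D]=sD$, where $s\in\C^\times$. Both $e_i$ and $f_i$ are of this kind. Let $v$ be the vector field $D\bmod\hbar$. Applying $D$ to $a*b-b*a$ and taking the coefficient of $\hbar$, we get
$$
v\{a,b\}=\{v(a),b\}+\{a,v(b)\}+h(a)v(b)-v(a)h(b).
$$
Equivalently, $[v,\xi_a]=\xi_{v(a)}+h(a)v-v(a)h$. Take divergences with respect to the volume form. Since $\dv\,\xi_a=\dv\,h=0$ and $[h,v]=sv$, we obtain
$$
\{\dv\,v,a\}=h(a)\,\dv\,v-s\,v(a).
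$$
So the function $z_0=-s^{-1}\dv\,v$ satisfies
$$
v(a)=\{z_0,a\}-h(a)z_0,\qquad h(z_0)=sz_0.
$$
The first equality means that $D\equiv\ad_K(z_0/\hbar)$ modulo $\hbar$. By the second, $\hbar^{-1}\bigl(D-\ad_K(z_0/\hbar)\bigr)$ satisfies the same assumptions as $D$. Iterating, we find $D=\ad_K\bigl(\sum_{n\geq0}\hbar^{n-1}z_n\bigr)$.
\end{proof}

For example, a symplectic variety has such a volume form.

\subsection{Homogeneous spaces}
Now let $X=G/H$, and let the action of $\U_\hbar(\g)$ deform that of $\g$. Then $(X,\pi)$ is a Poisson homogeneous space for the standard Poisson structure on $G$.

\begin{lemma}\label{volume}
The space $X$ has a volume form as in Proposition \ref{formal}.
\end{lemma}
\begin{proof}
We first show that at a generic point the fields $\xi_a$ and $h_i$ span the tangent space. The double of $\g$ is $\g\oplus\g$, and the annihilator of the Cartan subalgebra in $\g^*$ is $\n^+\oplus\n^-$. By \cite{Dr}, each $o\in X$ determines a Lagrangian subalgebra $\lf_o$ of the double. It satisfies $\lf_{go}=\Ad_g\lf_o$, and $\lf_o\cap\g^*$ is the kernel of $\pi$ on $T_o^*X$. So we need a point $o$ with $\lf_o\cap(\n^+\oplus\n^-)=0$.

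Fix $\lf=\lf_o$. By \cite{Kar}, see also \cite[Section 2]{EL}, there are parabolic subalgebras $\p_1,\p_2$ and an isomorphism $\theta$ between the semisimple parts of their Levi factors with the following property: $\lf\subset\p_1\oplus\p_2$, and for each element of $\lf$ its two semisimple components are related by $\theta$. Choose maximal nilpotent subalgebras $\vf_1,\vf_2$ of these semisimple parts with $\theta(\vf_1)\cap\vf_2=0$. Let $\n_m$, $m=1,2$, be the sum of $\vf_m$ and the nilradical of the parabolic subalgebra opposite to $\p_m$. Then $\n_m\cap\p_m=\vf_m$, so $\lf\cap(\n_1\oplus\n_2)=0$.

The subalgebra $\n_1\oplus\n_2$ is conjugate to $\n^+\oplus\n^-$. So the open set
$$
\{g\in G\times G\mid \Ad_g\lf\cap(\n^+\oplus\n^-)=0\}
$$
is non-empty. It is stable under left multiplication by $B^+\times B^-$. The product of $B^+\times B^-$ with the diagonal subgroup is dense, so this set meets the diagonal. This proves the claim.

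Let $2m$ be the generic rank of $\pi$. By the claim, some polyvector field $\Pi=\pi^m\wedge h_{i_1}\wedge\dots\wedge h_{i_r}$ of top degree is non-zero. The $h_i$ commute and preserve $\pi$, so they preserve $\Pi$. The fields $\xi_a$ preserve $\Pi$ as well, because they preserve $\pi$, $[h_i,\xi_a]=\xi_{h_i(a)}$, and $\pi^m\wedge\xi_b=0$ for all $b$. The form $\Pi^{-1}$ is the required one.
\end{proof}

\begin{thm}\label{homog}
For every equivariant star product on $G/H$ there are a unique triple $\tau$ and a unique moment map $\B_\tau\to F((\hbar))$ not vanishing on any $c_i$. Hence $F((\hbar))$ is either induced from a proper parabolic subgroup or Hamiltonian. In the Hamiltonian case, suppose that the action preserves $\Oc(X)[[\hbar]]$, where $\Oc(X)$ is the algebra of regular functions. Then the finite dimensional modules $\U\tr c^\la$ of Theorem \ref{alternative} lie in $\Oc(X)((\hbar))$.
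\end{thm}
\begin{proof}
The first two assertions follow from Lemma \ref{volume}, Proposition \ref{formal}, and Theorems \ref{inner} and \ref{alternative}.

Suppose that a finite dimensional submodule has non-zero image in $(F/\Oc(X))((\hbar))$. The leading coefficients of that image span a non-zero finite dimensional $\g$-submodule of $F/\Oc(X)$. Its elements have poles along some prime divisor, and the orders of these poles are bounded. But $\g$ acts transitively, so one of its vector fields is generically transversal to the divisor. This field raises the order of a pole, which is a contradiction.
\end{proof}

\end{document}
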